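# Threshold for the Formation of Standing Light in Collisions of Small-Amplitude Gap Solitons

Claude

*Autonomous unpublished manuscript*

## Abstract

An analytical theory is developed for symmetric collisions of slow in-phase solitons in a fiber grating. Earlier simulations found merger in a finite interval of the soliton parameter $\theta$, and elastic collisions below it. We prove that capture into a standing bound pair persists at arbitrarily small $\theta$, with the sharp velocity threshold $c_{\rm cr}\simeq K\theta^3$. The constant $K$ is given by an explicit integral, which is shown to be nonzero. Multiple collisions are described too. Each one lowers the effective squared velocity by the same amount, $K^2\theta^6$. This law determines the exit velocity above the threshold, and the shrinking separations and return times below it. The results hold for the full coupled-mode equations as $\theta\to0$, over any prescribed number of collisions. They also imply capture of a single soliton by a mirror terminating the grating.

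## I. INTRODUCTION

A Bragg grating written in a Kerr fiber supports gap solitons [1]. They are known in an exact form at every velocity below that of light in the fiber [2], and the lighter ones have been found to be stable [3]. Moving solitons have been observed [4]. Proposed ways of slowing or stopping them include local defects [5] and grating-assisted couplers [6].

Mak, Malomed and Chu [7] found numerically that a collision in a uniform grating may be enough. Two in-phase solitons merged into a standing pulse when their velocities were below $\approx0.2$ and $0.15\pi<\theta<0.35\pi$. Collisions at smaller $\theta$ were classified as elastic, in line with the nonlinear Schrödinger (NLS) limit. Further simulations of collisions in gratings were reported in Ref. [8].

The physical explanation of capture is well known: radiation may carry away more than the kinetic energy of the pair [9]. The closest analytical result is due to Khaykovich and Malomed [10], for the NLS equation with a weak quintic term. They estimated a threshold cubic in the amplitude by extrapolating a formula derived for *fast* collisions. Thresholds have also been calculated in finite-dimensional models of vector solitons [11]. Rigorous results for slow NLS solitons cover the attraction of an in-phase pair before it collides [12], and the nearly elastic rebound of an out-of-phase pair [13]. We know of no derivation of the capture threshold for the grating equations, whose Hamiltonian has the additional difficulty of being unbounded in both directions.

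The objective of this paper is to derive that threshold, along with the motion that follows capture. The model is introduced in Section II. Section III states the main result and sets up its proof. Radiation is calculated and estimated in Section IV, and the proof is completed in Section V, which deals with multiple collisions. Special cases are considered in Section VI, and Section VII concludes the paper.

## II. THE MODEL

The counterpropagating waves obey
$$
\begin{aligned}
iu_t+iu_x+v+(\sigma|u|^2+|v|^2)u&=0,\\
iv_t-iv_x+u+(\sigma|v|^2+|u|^2)v&=0,
\end{aligned}\tag{1}
$$
with $\sigma=1/2$ in a fiber. The soliton with velocity $c=\tanh a$ is [2]
$$
u=\frac{\alpha e^{a/2+i\Theta}\sin\theta}{\cosh(\zeta-i\theta/2)},\qquad
v=-\frac{\alpha e^{-a/2+i\Theta}\sin\theta}{\cosh(\zeta+i\theta/2)}.\tag{2}
$$
Here $\alpha^{-2}=1+\sigma\cosh2a$, $\zeta=(x-ct)\cosh a\sin\theta$, and
$$
\Theta=-(t-cx)\cosh a\cos\theta+2\sigma\alpha^2\sinh(2a)\arctan[\tanh\zeta\tan(\theta/2)].
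$$

We set $X=\theta x$, $\tau=\theta^2t/2$, $\mu=\theta^2/4$, $\kappa=(1-\sigma)/(1+\sigma)$, and
$$
u-v=\frac{2\theta e^{i(\tau-t)}}{\sqrt{1+\sigma}}\,p,\qquad
u+v=-\frac{i\theta^2e^{i(\tau-t)}}{\sqrt{1+\sigma}}\,q.\tag{3}
$$
For $U=(p,q)$, Eqs. (1) become, without approximation,
$$
\begin{gathered}
iU_\tau=AU-N(U),\qquad AU=\big(p-q_X,\ q+(p_X-q)/\mu\big),\\
N(U)=(2\rho p+4i\kappa\mu jq,\ 2\rho q-4i\kappa jp),
\end{gathered}\tag{4}
$$
where $\rho=|p|^2+\mu|q|^2$ and $j={\rm Im}(\bar pq)$. The energy (norm) and Hamiltonian,
$$
E=\int\rho\,dX,\qquad H=\int\big(|p_X|^2-|q-p_X|^2+\rho-\rho^2+4\kappa\mu j^2\big)dX,\tag{5}
$$
are conserved. The momentum balance is
$$
\partial_\tau{\rm Im}(\bar pp_X+\mu\bar qq_X)+\partial_X\big[{\rm Re}(\bar qp_X-\bar pq_X)-\rho^2+4\kappa\mu j^2\big]=0.\tag{6}
$$

The operator $A$ is self-adjoint for the product $\langle U,U'\rangle={\rm Re}\int(\bar pp'+\mu\bar qq')dX$, whose norm we denote by $\|U\|$. Define $\omega(k)\ge0$ by $\omega(1+\mu\omega)=k^2$, and put $\Omega=1+\omega$, $b=1+\mu\omega$. The two branches of the spectrum of $A$ are $\Omega$ and $1-1/\mu-\omega$, with projectors $\Pi_+$ and $\Pi_-$. Their normalized amplitudes are
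$$
\hat\psi=\beta(\hat p-i\mu k\hat q/b),\qquad
\hat\psi_-=\sqrt\mu\,\beta(\hat q-ik\hat p/b),\qquad
\beta=(1+\mu k^2/b^2)^{-1/2}.\tag{7}
$$

Below, "const" is independent of $\mu$, whereas **the symbols $\lesssim$ and $O(\cdot)$ may hide a fixed power of $|\ln\mu|$**. The symbol $o(\cdot)$ has its usual meaning, and $\langle k\rangle=(1+k^2)^{1/2}$.

The weights satisfy ${\rm const}\,\langle k\rangle\le\Omega\le\langle k\rangle^2$ and $\mu\Omega\le b\le\Omega$. Hence, by Eq. (7), uniformly in small $\mu$,
$$
\|U\|_0^2\equiv\langle U,|A|U\rangle\asymp\int(\Omega|\hat p|^2+b|\hat q|^2)dk,\qquad
\|U\|_1\equiv\|\Omega U\|_0\le\|AU\|_0 .\tag{8}
$$
Also $\Omega(k+k')\le{\rm const}\,[\Omega(k)+\Omega(k')]$, and likewise for $b$. The first component of $N$ is cubic in $(p,\sqrt\mu q)$ and the second in $(p,q)$, with bounded coefficients. Young's inequality therefore gives, for the trilinear form and in any order of its arguments,
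$$
\|N(U_1,U_2,U_3)\|_0\le{\rm const}\,\|U_1\|_0\|U_2\|_1\|U_3\|_1.\tag{9}
$$

At $\mu=0$, Eqs. (4) reduce to $p=Q$, $q=Q_X$, with $iQ_\tau+Q_{XX}-Q+2|Q|^2Q=0$. In expressions involving only $Q$, we write $\rho=|Q|^2$ and $j={\rm Im}(\bar QQ_X)$. The even two-soliton solutions of this equation [14] can be written as $Q_m=\eta e^{i\varphi}(G/F)(\eta X)$, where
$$
\begin{aligned}
G&=2\big[(C+iS)\cosh X\cosh dX-(C+iDS)\,d^{-1}\sinh X\sinh dX\big],\\
F&=\cosh^2X+d^{-2}\sinh^2dX+(1-D)S^2,\qquad d^2=D.
\end{aligned}\tag{10}
$$
The real parameters $m=(\eta,\varphi,D,S,C)$ are constrained by $C^2+DS^2=1$. Let $\partial_0$ denote the derivative along the NLS flow. Then $\eta$ and $D$ are constant, and
$$
\partial_0S=2\eta^2C,\qquad\partial_0C=-2\eta^2DS,\qquad\partial_0\varphi=\eta^2(1+D)-1.\tag{11}
$$
Furthermore,
$$
\int|Q_m|^2=4\eta,\qquad
H_0\equiv\int(|Q_X|^2+\rho-\rho^2)=4\eta-\tfrac43\eta^3(1+3D).\tag{12}
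$$
The pair is free for $D<0$ and bound for $D>0$, and collisions occur at $S=0$. The border $D=0$ is the double-pole solution.

## III. COLLISIONS BETWEEN SOLITONS

### A. The capture threshold

The initial condition is the sum of a soliton (2), placed at $x_0$ with velocity $-c$, and its mirror image under $(u,v)(x)\mapsto-(v,u)(-x)$. Then $p$ is even and $q$ is odd at all times. We take
$$
c=\gamma\theta^3,\qquad e^{\theta x_0}=2y_0/\theta^2,\tag{13}
$$
with fixed $\gamma\ge0$ and $y_0>0$. Large $y_0$ represents incidence from far away.

Consider the double-pole solution, for which $\bar G=2[(1-2i\tau)\cosh X-X\sinh X]$, $F=\cosh^2X+X^2+4\tau^2$, and $\rho=(\ln F)_{XX}$. Define
$$
\begin{gathered}
I(k)=\iint e^{ikX-i(1+k^2)\tau}\,\rho_{\tau\tau}\,\frac{(ik-\partial_X)^2\bar G}{F}\,dX\,d\tau,\\
K^2=\frac{\sigma^2}{8\pi(1+\sigma)^2}\int_{-\infty}^{\infty}\frac{|I(k)|^2}{(1+k^2)^3}\,dk .
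\end{gathered}\tag{14}
$$
The first integral converges absolutely. For a fiber, the prefactor of the second is $1/(72\pi)$.

Let $y(s)$ be the continuously differentiable solution of
$$
y''=e_ny,\qquad e_n=\gamma^2-y_0^{-2}-nK^2,\qquad y(0)=y_0,\quad y'(0)=-\gamma y_0,\tag{15}
$$
where $n$ counts the zeros of $y$ already passed. It satisfies $y'^2=1+e_ny^2$.

**Theorem.** *Fix $\sigma>0$, $\gamma\ge0$, $y_0>0$ and any $s_*>0$. Then $0<K<\infty$. For sufficiently small $\theta$ there is a path $m(t)$, $0\le t\le s_*\theta^{-4}$, such that*
$$
\|p-Q_m\|_{H^1}+\|q-\partial_XQ_m\|_{H^1}+|\eta-1|\lesssim\theta^2 .\tag{16}
$$
*Moreover, $\theta^2S-y(\theta^4t)\to0$ and $C-y'(\theta^4t)\to0$ uniformly on this interval as $\theta\to0$.*

Wherever $y\neq0$, the field consists of two solitons, see Eq. (19) below. To leading order they are located at $\pm\xi$, with $e^{\theta\xi}=2|y|/\theta^2$, and move with velocities $\pm\theta^3y'/y$. The effective squared velocity, $c_n^2=(\text{velocity})^2-4\theta^2e^{-2\theta\xi}$, is therefore asymptotically constant between collisions. After $n$ collisions,
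$$
c_n^2=c_0^2-nK^2\theta^6+o(\theta^6).\tag{17}
$$
Negative values correspond to a bound pair. Thus **the capture threshold is $c_{\rm cr}\simeq K\theta^3$**.

Above the threshold ($e_1>0$), the solitons collide once and separate, their velocity approaching $(c_0^2-K^2\theta^6)^{1/2}$. Below it ($e_1<0$), they keep returning. The time between collisions $n$ and $n+1$, and the largest half-distance reached between them, are
$$
\Delta t_n\simeq\frac{\pi}{\theta|c_n|},\qquad
\xi_n=\frac1\theta\Big[\ln\frac{2\theta}{|c_n|}+o(1)\Big].\tag{18}
$$
Both decrease with $n$. As $s_*$ is arbitrary, any prescribed number of collisions is covered.

### B. The two-soliton family and its radiation modes

Fix a constant $M$ that exceeds by at least 2 the maxima of $|y|$ and $|y'|$, and the number of zeros of $y$, on $[0,s_*]$. We call $m$ *admissible* if $|\eta-1|,|D|\le1/4$ and $|C|,\theta^2|S|\le M$. In particular, $\mu\lesssim\langle S\rangle^{-1}$. The coordinates used are $(\eta,\varphi,S,D)$ for $|S|\le3/2$, and $(\eta,\varphi,\ln|S|,\nu)$ for $|S|\ge1$, where $\nu=C/S$ and $D=S^{-2}-\nu^2$.

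A function is called *localized* if all its polynomially weighted Sobolev norms are $O(1)$. This holds for $Q_m$ and its derivatives in $m$. The unweighted Sobolev norms of $Q_m$ are bounded by constants. Expanding Eq. (10) at large $|S|$ gives
$$
Q_m=e^{i\varphi'}\sum_\pm\eta\,e^{i\eta\nu(\pm X-\ell)}\,{\rm sech}\,\eta(\pm X-\ell)+O(S^{-2}),\tag{19}
$$
with $\eta\ell=\ln2|S|$ and $\varphi'=\varphi+\frac\pi2{\rm sgn}\,S+\nu(\eta\ell-1)$. The remainder is measured in the weighted norms, and its first derivatives in $m$ are $O(S^{-1})$. The logarithms hidden here are powers of $\ln|S|$.

The symplectic form ${\rm Im}\int\bar ww'$, restricted to the tangent space of the family, has an $O(1)$ inverse. At large $|S|$ this follows from Eq. (19). The tangent vectors approach even combinations of the one-soliton modes $if$, $f'$, $iXf$, $(Xf)'$, where $f={\rm sech}X$ (rescaled by $\eta$), and the symplectic matrix of these modes is nondegenerate. At bounded $S$, the two integrals (12) have independent differentials and generate independent commuting flows tangent to the family. The matrix is then block triangular with invertible blocks, and compactness applies.

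For $\eta=1$, $\varphi=0$, the Jost solution of $\Phi_{1X}=Q\Phi_2$, $\Phi_{2X}=-ik\Phi_2-\bar Q\Phi_1$ is
$$
\begin{aligned}
n_k\Phi_1&=-k^2-ik\frac{F_X}{F}+\frac{F_{XX}+i\partial_0F}{2F}-1-D,\\
n_k\Phi_2&=\frac{\bar G_X-ik\bar G}{F},\qquad n_k^2=(k^2+1+D)^2-4D .
\end{aligned}\tag{20}
$$
It is normalized by $|\Phi_1|^2+|\Phi_2|^2=1$. In general, one replaces $(X,k)$ by $(\eta X,k/\eta)$ and multiplies $\Phi_2$ by $e^{-i\varphi}$. Put $\Omega_0=1+k^2$ and $Lw=i(w_{XX}-w+4|Q|^2w+2Q^2\bar w)$.

We use the following known properties of squared eigenfunctions [15]. The pair $(\delta Q,\delta\bar Q)=e^{ikX-i\Omega_0\tau}(\Phi_1^2,-\Phi_2^2)$ solves the linearized NLS system. The associated transform $\mathcal T$ annihilates tangent vectors to the two-soliton family, and any $w$ symplectically orthogonal to them is recovered from $z=\mathcal Tw$:
$$
\begin{gathered}
z(k)=\int e^{-ikX}(\bar\Phi_1^2w+\bar\Phi_2^2\bar w)dX,\\
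w=\mathcal T^{-1}z\equiv\frac1{2\pi}\int(e^{ikX}\Phi_1^2z-e^{-ikX}\bar\Phi_2^2\bar z)dk .
\end{gathered}\tag{21}
$$
The first property is equivalent to
$$
\mathcal TL+(\partial_0\mathcal T)=-i\Omega_0\mathcal T.\tag{22}
$$
These results are stated for simple eigenvalues, $D\ne0$, and extend to $D=0$ by continuity. For even $w$, orthogonality to the odd tangent vectors of the full eight-parameter family is automatic.

By Eq. (20), each $\Phi_i^2$ is a finite sum of products of a coefficient $a(X,m)$ and a smooth bounded function of $(k,\eta,D)$. Each coefficient is bounded and has localized derivatives. In $\Phi_2^2$ the coefficients are themselves localized. We identify functions of $k$ with their inverse Fourier transforms. Then $\mathcal T$ and $\mathcal T^{-1}$ have $O(1)$ norms in every $H^s$, also with the weight $\langle X\rangle$.

### C. The mode of analysis

Following the usual modulation method [12,16], we write $\psi=Q_m+w$, with $w$ symplectically orthogonal to the family. The implicit function theorem allows this as long as $w$ is bounded by a positive power of $\mu$. Set $U_m=(Q,Q_X+\mu Y)$, where $Y=Q_{XXX}+2\rho_XQ+4i\kappa jQ$. Substitution in Eq. (4) gives
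$$
\partial_0U_m=-i[AU_m-N(U_m)]+\mu\Xi,\tag{23}
$$
where $\Xi$ and its derivatives in $m$ are localized. With $r=U-U_m$, define
$$
W\equiv U_\tau-\partial_0U_m=-i[Ar-N(U)+N(U_m)]-\mu\Xi .\tag{24}
$$

*Initial state.* In the variables (3), the soliton (2) is a sech pulse with wave number $\mp c/\theta$, plus an $O(\mu)$ correction, plus $O(\mu^2)$. The correction to $p$, and hence to $\psi$, is that of the quiescent soliton. It is real and even about the center, so at this order it changes only $\eta$ in Eq. (19). Consequently, at $\tau=0$,
$$
\eta=1+O(\mu),\qquad\theta^2S=y_0+o(1),\qquad\nu=-\gamma\theta^2+O(\mu^2),
$$
and $r$ is $O(\mu)$ in all Sobolev norms.

Each soliton moves and rotates its phase at a rate $O(\mu)$, and their overlap contributes $O(\mu^2)$ to Eq. (4). Therefore $\|W(0)\|_0+\|Ar(0)\|_0\lesssim\mu$, and $\psi_\tau(0)$ is an $O(\mu)$ tangent vector plus $O(\mu^2)$. Differentiating the orthogonality conditions then gives $\dot m(0)=O(\mu)$ and $w_\tau(0)=O(\mu^2)$.

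*Working assumptions.* We consider the largest subinterval $[0,\tau_*]$ of $[0,s_*/(8\mu)]$ on which
$$
m\text{ is admissible},\qquad S\text{ has at most }M\text{ zeros},\qquad\|Ar\|_0\le\mu^{0.99}.\tag{25}
$$
The solution is bounded there, and hence remains smooth. We shall show that none of these restrictions is reached.

Put $\varrho=\mu+\sup\|r\|_0\lesssim\mu^{0.99}$. Equations (4), (7) and (24) imply
$$
\|r\|_1+\|W\|_0+\|\Omega^{3/2}w\|_{L^2}\lesssim\mu^{0.99},\qquad
\|\Pi_-r\|_0+\|q-p_X-\mu Y\|_{L^2}\lesssim\mu^{1.99},\tag{26}
$$
$$
p=Q+w+\tfrac\mu2Q_{XX}+O(\mu\varrho)\quad\text{in }H^{-2}.\tag{27}
$$

*Equations of motion.* Let $\epsilon=\dot m-\partial_0m$. Projecting Eq. (4) on the upper branch, and using $\omega=k^2-\mu\omega^2$ and Eq. (27), we obtain
$$
w_\tau+\epsilon\cdot\partial_mQ=Lw+i\mu\omega^2w+i\mu B(Q)+R_1+R_2,\tag{28}
$$
where
$$
\begin{gathered}
B(Q)=Q_{XXXX}+2\rho_{XX}Q+4i\kappa(j_XQ+2jQ_X)=-\delta H_1/\delta\bar Q,\\
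H_1=\int(-|Q_{XX}|^2+\rho_X^2+4\kappa j^2)dX .
\end{gathered}\tag{29}
$$
The term $R_2$ comes from $N(r)$ and is $O(\mu^{2.97})$ in $L^2$. Every other discarded term contains a localized factor and is at least quadratic in $(\mu,r)$. Hence
$$
\|R_1\|_{\rm loc}\equiv\|\langle X\rangle R_1\|_{H^{-6}}\lesssim\varrho^2.
$$

Pair Eq. (28) symplectically with the tangent vectors, and use the differentiated orthogonality conditions. The term $Lw$ drops out, because the linearized flow preserves the tangent spaces. This gives $\epsilon=O(\mu)$. At large $|S|$, the force $iB$ on each soliton is, up to $O(S^{-1})$, its phase factor times $i$ times a real even function. Its tangential part is thus a phase rotation, and
$$
\epsilon_\varphi=O(\mu),\qquad\text{all other components of }\epsilon\text{ are }O(\mu\langle S\rangle^{-1}+\varrho^2).\tag{30}
$$

*Conservation laws.* Orthogonality gives $E=4\eta+O(\varrho^2)$. Next, expand $H$ about $U_m$ using Eqs. (23) and (27). The leading term linear in $w$ vanishes by orthogonality to $\partial_0Q$, leaving $H=H_0(Q)+\mu H_1(Q)+O(\varrho^2)$.

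The value of $H_1$ on one soliton is even in $\nu$. So, by Eq. (19), $H_1(Q)$ is a smooth function of $\eta$ plus $O(\langle S\rangle^{-2})$. Comparison with $\tau=0$ yields
$$
\eta-\eta(0)=O(\varrho^2),\qquad D=O(\mu\langle S\rangle^{-2}+\varrho^2).\tag{31}
$$
By Eq. (11), applying $\partial_0$ or $\partial_0^2$ to any of our localized families now gains a factor $\langle S\rangle^{-1}$ or $\langle S\rangle^{-2}$, respectively.

Finally, $\dot S=2C+O(\mu+\varrho^2|S|)$ and $1-C^2=O(\mu+\varrho^2S^2)$. Thus $S$ passes monotonically, with $|\dot S|=2+o(1)$, through the zone where $|S|$ is less than $\varrho^{-1}$ divided by a suitable power of $|\ln\mu|$. There are at most $M+1$ passages. For $S_1\ge1$ it follows that
$$
\int\frac{d\tau}{\langle S\rangle}\lesssim\frac\varrho\mu,\qquad
\int_{\langle S\rangle\ge S_1}\frac{d\tau}{\langle S\rangle^2}\lesssim\frac1{S_1}+\frac{\varrho^2}{\mu}.\tag{32}
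$$

## IV. EMISSION OF RADIATION

### A. The radiation field

Let $z=\mathcal Tw$ and $g(m)=\mathcal T(iB(Q_m))$. Equations (22) and (28) give
$$
z_\tau=-i\Omega z+\mu g+R_3+R_4,\tag{33}
$$
with $\|R_3\|_{\rm loc}\lesssim\varrho^2$ and $\|R_4\|_{H^{-6}}\lesssim\mu^{2.97}+\mu\varrho\langle S\rangle^{-1}$.

Two new terms are included in these remainders. The first is $(\epsilon\cdot\partial_m\mathcal T)w$. It has localized coefficients, except for parts proportional to $\dot\eta$ and $\dot D$, which are put in $R_4$ by Eq. (30).

The second is the commutator of $\mathcal T$ with $i\mu\omega^2$. For a coefficient $a(X)$ of $\bar\Phi_1^2$, its Fourier kernel is proportional to
$$
\mu\,\frac{\omega(k)^2-\omega(k')^2}{k-k'}\,\widehat{a_X}(k-k').
$$
Since $a_X$ is localized, the resulting function of $k$ and its derivative are $O(\mu\varrho\langle k\rangle^3)$. It therefore belongs in $R_3$, as do the terms from $\bar\Phi_2^2$.

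The accumulated effect of $R_3$ is bounded by a standard local-smoothing argument:
$$
\Big\|\int_0^\tau e^{i\Omega\tau'}R_3\,d\tau'\Big\|_{H^{-6}}\lesssim\varrho^2\mu^{-3/4}.
$$
To see this, let $R=\langle-i\partial_X\rangle^{-6}R_3$. The frequencies $|k|\le\mu^{1/2}$ contribute $O(\varrho^2\mu^{-1}\mu^{1/4})$, because $\hat R=O(\varrho^2)$. Elsewhere $|\omega'|\ge\mu^{1/2}$. Minkowski's inequality in $X$ and Plancherel's theorem in $\tau'$ then give the bound ${\rm const}\,\mu^{-1/4}\|R\|_{L^1_XL^2_\tau}\lesssim\mu^{-3/4}\varrho^2$.

Now set $h=g/(i\Omega_0)+\partial_0g/\Omega_0^2$, so that $g-i\Omega_0h-\partial_0h=-\partial_0^2g/\Omega_0^2$. In the equation for $z-\mu h$, the terms $\mu\epsilon\cdot\partial_mh$ and $\mu(\Omega-\Omega_0)h$ are of the type $R_3$. Since $z_\tau(0)=O(\mu^2)$, Eq. (33) gives $z-\mu h=O(\varrho^2)$ initially. Hence, in $H^{-6}$,
$$
z=\mu h-\frac{\mu}{\Omega_0^2}\int_0^\tau e^{-i\Omega(\tau-\tau')}\,\partial_0^2g(m(\tau'))\,d\tau'+O(\varrho^2\mu^{-3/4}).\tag{34}
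$$

By Eq. (32), the two explicit terms are $O(\mu)$ in every $H^s$. The remaining part of $w=\mathcal T^{-1}z$ is $O(\mu^{1.23})$ in $L^2$ with the weight $\Omega^{-6}$, and $O(\mu^{0.99})$ with the weight $\Omega^{3/2}$. Interpolation to the weight $\Omega$ gives the exponent $(1.23+14\cdot0.99)/15>1$. Together with the bound on $\Pi_-r$ in Eq. (26), this proves
$$
\|\Omega w\|_{L^2}\lesssim\mu,\qquad\varrho\lesssim\mu,\qquad\|W\|\lesssim\mu.\tag{35}
$$
For the last estimate, use Eq. (24) for $\Pi_+W$, and $\|\Pi_-W\|\le{\rm const}\sqrt\mu\,\|W\|_0$.

### B. The lower branch and short waves

The indefinite Hamiltonian does not by itself prevent simultaneous growth of waves on the two branches. We exclude it by a transformation of the Foldy–Wouthuysen type [17].

Let $V=N'(U)$, a symmetric real-linear operator. Differentiating Eqs. (4) and (23) gives
$$
\begin{gathered}
W_\tau=-i(A-V)W+R_5,\\
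R_5=i[V-N'(U_m)]\partial_0U_m-\mu\partial_0\Xi-\epsilon\cdot\partial_m(\partial_0U_m).
\end{gathered}\tag{36}
$$
By Eqs. (9), (30) and (35), and because $\partial_\varphi\partial_0U_m=i\partial_0U_m$, we have $\|R_5\|_0\lesssim\mu/\langle S\rangle$.

Decompose the coefficients of $V$ in harmonics $e^{ilX}$, writing $V=\int V_l\,dl$. Operator norms below refer to $\|\cdot\|_0$. The coefficients are bilinear in $U$. For arguments $U_1,U_2$, the proof of Eq. (9) bounds the $L^2(dl)$ norm of $\|V_l\|$ by ${\rm const}\,\|U_1\|_0\|U_2\|_1$, and that of $\Omega(l)\|V_l\|$ by ${\rm const}\,\|U_1\|_1\|U_2\|_1$. With $l_0=1/(2\sqrt\mu)$, the Cauchy–Schwarz inequality yields
$$
\int\|V_l\|dl+\int_{|l|\le l_0}\|\partial_\tau V_l\|dl\le{\rm const},\qquad
\int_{|l|>l_0}\|V_l\|dl\le{\rm const}\,\mu.
$$
Indeed, $W$ contributes $O(\mu^{-1/4}\|W\|_0)$ to the second integral, and $r$ contributes $O(\mu^{3/4}\|r\|_1)$ to the third. The functions $U_m$ and $\partial_0U_m$ are bounded by constants in all Sobolev norms.

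Let $V^{\rm o}$ be the part of $\Pi_+V\Pi_-+\Pi_-V\Pi_+$ with $|l|\le l_0$. We solve
$$
\Gamma iA-iA\Gamma=iV^{\rm o}
$$
by division in Fourier space. For the complex-linear part of $V$, the divisors are differences between the two branches, of modulus at least $1/\mu$. For the antilinear part, they are $2-1/\mu\pm[\omega(l-k)-\omega(k)]$. These exceed $1/(3\mu)$ in modulus, since $|\omega'|\le\mu^{-1/2}$. Therefore $\|\Gamma\|+\|\Gamma_\tau\|\le{\rm const}\,\mu$.

With $V^{\rm d}=\Pi_+V\Pi_++\Pi_-V\Pi_-$, the function $\tilde W=(1+\Gamma)W$ satisfies
$$
\|\tilde W_\tau+i(A-V^{\rm d})\tilde W\|_0\le{\rm const}\,(\mu\|W\|_0+\|R_5\|_0).
$$
The branches are now decoupled, so the sign of the lower one can be reversed. Define
$$
\mathcal G=\langle\tilde W,(\Pi_+-\Pi_-)(A-V^{\rm d})\tilde W\rangle=\|\tilde W\|_0^2+O(\mu^2),
$$
where the last equality uses Eq. (35).

The term $-i(A-V^{\rm d})\tilde W$ makes no contribution to $d\mathcal G/d\tau$. In $V_\tau$ we substitute $U_\tau=\partial_0U_m+W$. The first part contributes $O(\mu^2/\langle S\rangle)$. The second contributes at most ${\rm const}\,\|W\|\|\tilde W\|\|\tilde W\|_0\lesssim\mu^2\|W\|_0$, by Hölder's inequality and $\|\cdot\|_{L^4}^2\le{\rm const}\,\|\cdot\|_{L^2}\|\cdot\|_{H^{1/2}}$. Thus
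$$
\frac{d\mathcal G}{d\tau}\le{\rm const}\,\mu\|W\|_0^2+O\Big(\frac{\mu^2+\mu\|W\|_0}{\langle S\rangle}\Big).
$$
The first coefficient contains no logarithm, and $\mu\tau\le s_*/8$. Gronwall's inequality and Eq. (32) give $\sup\|W\|_0^2\lesssim\mu^2+\mu\sup\|W\|_0$. By Eq. (24),
$$
\|W\|_0+\|Ar\|_0\lesssim\mu.\tag{37}
$$
This improves the last assumption in (25) and establishes Eq. (16) on $[0,\tau_*]$.

### C. The amplitude emitted in one collision

Along the double-pole orbit ($\eta=C=1$, $D=\varphi=0$, $S=2\tau$), define
$$
\mathcal A(k)=-\Omega_0^{-2}\int_{-\infty}^{\infty}e^{i\Omega_0\tau}\,\partial_\tau^2g\,d\tau.\tag{38}
$$
This integral converges absolutely and decays faster than any power of $k$. It equals $\int e^{i\Omega_0\tau}g\,d\tau$, regularized by integration by parts. Time integrals in this subsection are understood in that sense, so total derivatives integrate to zero.

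Let $\delta$ be the variation along the radiation mode introduced before Eq. (21). Equations (21) and (29) give $\bar{\mathcal A}=i\int\delta H_1\,d\tau$. Denote the integrals over $X$ of $|Q_{XX}|^2$, $\rho_X^2$, $j^2$ and $\rho^3$ by $J_1,\dots,J_4$. Solutions of the NLS equation satisfy
$$
\begin{gathered}
\frac d{d\tau}\big(J_1-\tfrac52J_2-6J_3+2J_4\big)=0,\\
\frac d{d\tau}\iint_{X'<X}\rho(X')j(X)\,dX'dX=J_2-J_4,\\
\frac d{d\tau}\int X\big[{\rm Im}(\bar Q_XQ_{XX})-3\rho j\big]dX=2J_1-\tfrac{15}4J_2-9J_3+2J_4 .
\end{gathered}\tag{39}
$$
The first is the fifth NLS conservation law [14]. The other two follow by integration by parts from the NLS equation and its consequences $\rho_\tau=-2j_X$ and $j_\tau=-(2|Q_X|^2-\rho_{XX}/2-\rho^2)_X$. Their use here is in the spirit of Kodama's normal form [18].

These identities can be varied, since each resulting term has a decaying factor. The variation of the conserved quantity vanishes: it is constant, and it also equals $e^{-i\Omega_0\tau}$ times a function whose derivative tends to zero. For $\mathcal J_i=\int\delta J_i\,d\tau$ we find
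$$
\mathcal J_1=8\mathcal J_3,\qquad\mathcal J_2=\mathcal J_4=4\mathcal J_3,\qquad\int\delta H_1\,d\tau=-4(1-\kappa)\mathcal J_3 .
$$

Put $\Lambda=e^{ikX-i\Omega_0\tau}F^{-1}(ik-\partial_X)^2\bar G$. Equation (20) gives $e^{ikX-i\Omega_0\tau}\Phi_1\Phi_2=-\Lambda_X/\Omega_0^2$. The Jost equations and the continuity equation then imply $\delta\rho=\Lambda_{XX}/\Omega_0^2$ and $\delta j=-\Lambda_{X\tau}/(2\Omega_0^2)$. Since $j=-(\ln F)_{X\tau}/2$, integration by parts yields $4\mathcal J_3=2I/\Omega_0^2$. Consequently,
$$
|\mathcal A|=\frac{4\sigma}{1+\sigma}\,\frac{|I(k)|}{(1+k^2)^2},\qquad
\frac1{2\pi}\int(1+k^2)|\mathcal A|^2dk=64K^2<\infty.\tag{40}
$$

To prove that $K>0$, we evaluate $I$ as $k\to+\infty$. At fixed $X$, close the $\tau$ contour in the lower half-plane. The only pole is at $2i\tau=(\cosh^2X+X^2)^{1/2}\ge1+{\rm const}\,X^2$. Its residue is $\exp[-\frac12\Omega_0(\cosh^2X+X^2)^{1/2}]$ times $e^{ikX}$ and a polynomial in $k$, whose coefficients grow at most exponentially in $X$. Laplace's method therefore applies at $X=0$.

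Substitute $X=\lambda/k$ and $1-2i\tau=(Z-\lambda^2)/k^2$. To leading order,
$$
F\simeq\frac{2Z}{k^2},\qquad
\rho_{\tau\tau}\simeq k^6\Big(\frac{96\lambda^2}{Z^4}-\frac{16}{Z^3}\Big),\qquad
\frac{(ik-\partial_X)^2\bar G}{F}\simeq k^2\Big[\frac{2(\lambda+i)^2}{Z}-1\Big],
$$
and $e^{-i\Omega_0\tau}\simeq e^{(Z-\lambda^2-\Omega_0)/2}$. Taking the residue at $Z=0$ gives
$$
\begin{aligned}
I(k)&\simeq\pi k^5e^{-\Omega_0/2}\int e^{i\lambda-\lambda^2/2}\Big[(\lambda+i)^2\Big(\frac{\lambda^2}2-\frac23\Big)+2-2\lambda^2\Big]d\lambda\\
&=\frac{\pi\sqrt{2\pi}}{e}\,k^5e^{-k^2/2}.
\end{aligned}\tag{41}
$$
Hence $I(k)\ne0$ for all large $k$, and $K>0$.

## V. MULTIPLE COLLISIONS

### A. The field between collisions

Consider a time at which $|S|\ge\mu^{-3/4}$, preceded by zeros $\tau_1,\dots,\tau_n$ of $S$. By Eqs. (32) and (35), the integral in Eq. (34) can be restricted to the windows $|\tau'-\tau_l|\le\mu^{-1/4}$, at a cost $O(\mu^{5/4})$ in $z$.

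In each window, Eqs. (30) and (31) place $m$ within $O(\mu^{3/4})$ of the double-pole orbit, up to a time shift and a constant phase $\varphi_l$. The case $C\simeq-1$ is included, because $(S,C)\to(-S,-C)$ only changes the sign of $Q$. Within the window, $e^{i\Omega(\tau'-\tau_l)}$ may also be replaced by $e^{i\Omega_0(\tau'-\tau_l)}$. Interpolating the resulting $O(\mu^{5/4})$ error in $H^{-6}$ with the $H^{3/2}$ bound from Eq. (37), we obtain, in $H^1$,
$$
w=\mu\mathcal T^{-1}h+w_{\rm rad}+o(\mu),\qquad
w_{\rm rad}=\mu\mathcal T^{-1}\sum_{l=1}^ne^{i\varphi_l-i\Omega(\tau-\tau_l)}\mathcal A .\tag{42}
$$

The first term is a fixed deformation of each soliton. To identify it, let $L_+=-\partial_X^2+1-6f^2$, which is invertible on even functions. There is a real, even, exponentially decaying $f_1$ such that $L_+f_1-B(f)$ is a multiple of $f$ and $\int ff_1=0$. This follows from $L_+(Xf)'=-2f$ and $\int f(Xf)'\neq0$.

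Set $w_1=e^{i\varphi'}\sum_\pm f_1(X\pm\ell)$. Up to $O(S^{-1})$, this function is symplectically orthogonal to the family, and $\partial_0w_1-Lw_1-iB(Q)$ is tangent to it. Equation (22) gives $\mathcal Tw_1=h+O(S^{-1})$. Thus $\mathcal T^{-1}h=w_1+O(S^{-1})$.

The second term consists of packets that have left the solitons. To see this, approximate $\mathcal A$, in $L^2$ with the weight $\langle k\rangle$, by a smooth function of compact support avoiding $k=0$. The norm of $\mathcal T^{-1}$ in $H^1$ is bounded by a constant, so this approximation is uniform in $\mu$.

As $\tau-\tau_l\ge{\rm const}\,\mu^{-3/4}$, integration by parts in $k$ shows that $w_{\rm rad}=o(\mu)$ in $H^1(|X|\le\mu^{-1/2})$. Outside this interval, $\Phi_2$ is negligible and $\Phi_1$ is, on either side, a unimodular function of $k$. Different packets are asymptotically orthogonal by the same integration by parts, because $\tau_{l+1}-\tau_l\ge{\rm const}\,\mu^{-3/4}$. Equation (40) now gives
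$$
\|w_{\rm rad}\|_{H^1}^2=64nK^2\mu^2+o(\mu^2).\tag{43}
$$

### B. Balance of the Hamiltonian and momentum

By interpolation, the error in Eq. (27) is $o(\mu)$ in $H^1$. We insert Eqs. (26), (27) and (42) in the Hamiltonian (5), and expand to second order.

The first variation of $H_0$ vanishes on $w$. On the $O(\mu^2)$ error in Eq. (27), it gives $O(\mu^2/|S|)$. Second-order terms coupling $w_{\rm rad}$ to a function concentrated at the solitons are $o(\mu^2)$. The other second-order terms are the quantity (43) and two separated copies of fixed one-soliton integrals. Therefore
$$
H=H_0(Q)+\mu H_1(Q)+\mu^2h_2+64nK^2\mu^2+o(\mu^2),
$$
where $h_2$ is independent of time and of $n$.

Since $\eta-1=O(\mu)$ and $\eta-\eta(0)=O(\mu^2)$, the part $4\eta-\frac43\eta^3$ of $H_0$ changes by $O(\mu^3)$. The term $\mu H_1$ changes by $O(\mu^{5/2})$. Conservation of $H$ and Eq. (12) thus yield
$$
D=D(0)+16nK^2\mu^2+o(\mu^2)=-\theta^4[e_n+o(1)]\qquad(|S|\ge\mu^{-3/4}).\tag{44}
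$$

To follow the solitons through their turning points, we also need the force. Let $P$ be the integral of the momentum density in Eq. (6), weighted by a fixed smooth step that rises from 0 to 1 on $[-1,1]$. Suppose that $\theta^2|S|$ is bounded away from zero.

The corrections $\mu w_1$ and $\mu Q_{XX}/2$ have, to leading order, the phase of the soliton. They carry no momentum at order $\mu$, so $P=2\nu+o(\mu)$. On $[-1,1]$ we have $p=2e^{i\varphi'}|S|^{-1}\cosh X+o(\mu)$ in $H^1$, and $q=p_X+o(\mu)$ in $L^2$. After integrating the term with $q_X$ by parts, Eq. (6) gives
$$
dP/d\tau=-4S^{-2}+o(\mu^2).\tag{45}
$$

### C. The limiting motion

Put $s=\theta^4t=8\mu\tau$ and $y_\theta=\theta^2S$. Then $dy_\theta/ds=C+o(1)$ is bounded. Every sequence $\theta\to0$ therefore has a subsequence along which the endpoint $8\mu\tau_*$ converges and $y_\theta$ converges uniformly to a function $\tilde y$.

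Where $\tilde y\ne0$, Eq. (45) shows that $\nu/\theta^2=C/y_\theta$ converges locally uniformly, and that $(\tilde y'/\tilde y)'=-\tilde y^{-2}$. Equation (44) and the constraint $C^2+DS^2=1$ give $\tilde y'^2=1+e_n\tilde y^2$. Together these imply $\tilde y''=e_n\tilde y$.

Near the zeros, we use Eq. (31) for $|S|\le\mu^{-3/4}$ and Eq. (44) otherwise. They give $|1-C^2|\le{\rm const}\,y_\theta^2+o(1)$. By continuity, $C$ stays near one of the values $\pm1$ while $y_\theta$ is small. Every zero of $\tilde y$ is thus a crossing with continuous slope $\pm1$, and it corresponds to exactly one zero of $S$.

Hence $\tilde y$ is the solution $y$ of Eq. (15), and $C$ converges uniformly to $y'$. By the choice of $M$, together with Eqs. (31) and (37), none of the restrictions (25) is reached for small $\theta$. It follows that $\tau_*=s_*/(8\mu)$. The limit does not depend on the subsequence, which completes the proof of the theorem. ∎

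## VI. SPECIAL CASES

### A. Energy loss and initially quiescent solitons

Repeating the derivation of Eq. (43) in $L^2$, and dividing by $E\simeq4$, gives the share of the energy radiated in one collision:
$$
\frac{\Delta E}{E}\simeq\frac{\sigma^2\theta^4}{8\pi(1+\sigma)^2}\int\frac{|I(k)|^2}{(1+k^2)^4}\,dk<K^2\theta^4.\tag{46}
$$
A collision at small $\theta$ may therefore look elastic and still bind the pair.

For initially quiescent solitons, $\gamma=0$, all the $e_n$ are negative. Their oscillations, which would be periodic in the NLS limit, contract according to Eq. (18).

As a check on the calculation, $K$ and $\Delta E$ vanish at $\sigma=0$. In that case Eqs. (1) are the integrable massive Thirring model [19], a fact not used in the derivation.

### B. Capture of a single soliton by a mirror

The symmetric solution, restricted to $x>0$, solves Eqs. (1) with the boundary condition $u(0,t)=-v(0,t)$. This describes a grating terminated by a lossless mirror with reflection phase $\pi$. The theorem thus shows that a single soliton incident below the threshold $K\theta^3$ is captured by the mirror, and bounces as prescribed by Eq. (18). In this setting the required symmetry is enforced by the geometry.

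## VII. CONCLUSION

We have shown that radiative capture of symmetric in-phase gap solitons has no lower threshold in energy. At small $\theta$, it occurs below the velocity $K\theta^3$, with $K>0$ given by Eq. (14). Each collision reduces the effective squared velocity by $K^2\theta^6$. The captured solitons form a standing pair that tightens with each collision, while losing an energy share of order $\theta^4$ each time.

The result is asymptotic in $\theta$, so it does not determine the border of the merger region at finite $\theta$, and $K$ has been left as an integral. The theorem covers any fixed number of collisions. It does not describe the eventual relaxation of the pair into one soliton, which requires longer times.

Exact mirror symmetry is also assumed. Slow in-phase collisions are known to be very sensitive to a phase mismatch [20], and symmetry breaking was seen in Ref. [7] at the lower edge of the merger region. This suggests that the edge at $\theta\approx0.15\pi$ reflects the growth of asymmetry in the simulations. A quantitative theory of that effect remains to be developed.
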